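# Hyperbolic manifolds with convex boundary: a proof by counting fixed points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlenker proved that a hyperbolic metric with smooth, strictly convex boundary on a compact 3-manifold is determined by the induced metric on the boundary, and also by the third fundamental form. He also described the boundary metrics that occur. We give a short proof of both theorems. Uniqueness comes from the Brouwer degree: an isometry between two convex boundaries has at most two "exterior fixed points", and unless it is a congruence the two bodies can be placed so that it has three. For the induced metric this argument needs no smoothness. Existence then follows by the continuity method, without infinitesimal rigidity or the Nash–Moser theorem.

## 1. Introduction

Let $M$ be a compact connected oriented 3-manifold with boundary $S\neq\emptyset$, whose interior carries a complete convex cocompact hyperbolic metric. The ball and the solid torus are allowed, and $S$ may be compressible. Orientability is only a convenience; see §8.

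Call a hyperbolic metric on $M$ *admissible* if it is smooth up to $S$ and the second fundamental form $\mathrm{II}$ of $S$ is positive definite. Admissible metrics exist: smooth a neighbourhood of the convex core. Write $\mathrm I$ and $\mathrm{III}$ for the first and third fundamental forms of $S$.

**Theorem 1** (Schlenker [S2]). *Let $h$ be a smooth metric on $S$, with curvature $K$.*

**(I)** *There is an admissible metric with $\mathrm I=h$ if and only if $K>-1$.*

**(III)** *There is an admissible metric with $\mathrm{III}=h$ if and only if $K<1$ and every closed geodesic of $h$ that is contractible in $M$ has length greater than $2\pi$.*

*In each case the admissible metric is unique, up to a diffeomorphism that fixes $S$ pointwise and is homotopic to the identity relative to $S$.*

Such a diffeomorphism is isotopic to the identity [Wa, Theorem 7.1], so this is uniqueness up to isotopy.

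### Previous work

For the ball, (I) is due to Alexandrov and Pogorelov [Po], and (III) to Schlenker [S1], after the polyhedral theorem of Hodgson and Rivin [HR]. Labourie [La] proved existence in (I). The Fuchsian case of (III) is in [LS].

The proof in [S2] shows that the map sending a metric to its boundary data is a covering of a simply connected space. It has three main steps.

1. Infinitesimal rigidity is proved with the Pogorelov map and with Hölder and Sobolev estimates across the limit set.
2. Local invertibility uses the Nash–Moser theorem.
3. Properness uses compactness theorems obtained from pseudo-holomorphic curves, the Ahlfors–Bers theorem, and a comparison between the convex core and the conformal boundary.

Dular and Schlenker [DS, §3] recently simplified step 1. They fix a gauge by solving an elliptic boundary value problem on $M$, and then integrate by parts. The simplest proof of Theorem 1 that I know of is that of [S2] with this replacement.

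### What is new

We prove global uniqueness directly, without a deformation argument or any elliptic theory (§§3–5). Uniqueness gives openness, by invariance of domain (§6). Closedness rests on one maximum principle (§7). We use no infinitesimal rigidity, none of the tools named in steps 1–3, and no previously known case of Theorem 1. All topological types are treated together.

For the induced metric the argument proves more. A *$\Gamma$-body* is a closed convex set $C\subsetneq\mathbb H^3$ with nonempty interior, together with a free, properly discontinuous, cocompact action of a group $\Gamma$ on $C$ by isometries of $\mathbb H^3$.

**Theorem 2.** *Let $f:C_1\to C_2$ be an equivariant orientation-preserving homeomorphism of $\Gamma$-bodies that preserves the lengths of curves in the boundary. Then $f$ agrees on $\partial C_1$ with an equivariant isometry $C_1\to C_2$.*

No regularity or strict convexity is assumed, and to my knowledge the theorem is new in this generality. For trivial $\Gamma$ it is Pogorelov's rigidity theorem in $\mathbb H^3$ [Po]. For convex cores with nonempty interior it is the uniqueness conjectured by Thurston, which is proved in [DS] using Theorem 1. See [Pr, LLR] for related non-smooth results.

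The idea of proving rigidity by arranging too many fixed points comes from the work of He and Schramm on circle domains [HS]. The gain of a derivative in §6 is in the spirit of Nirenberg [Ni], and the dimension count there is Thurston's [Th]. The estimate in §7 is of Weyl–Pogorelov type, weighted by a support function as in Tso [Ts]. The path of metrics in §8 is the one used in [HR, S2].

## 2. Preliminaries

We regard $\mathbb H^3$ and de Sitter space $dS=\{\langle Y,Y\rangle=1\}$ as quadrics in Minkowski space. Let $G\cong PSL_2(\mathbb C)$ be the group of orientation-preserving isometries of $\mathbb H^3$.

Choose an origin $o=(1,0)$. The chart $(t,x)\mapsto x/t$ identifies $\mathbb H^3$ with the open unit ball of $\mathbb R^3$, and $dS\cap\{t>0\}$ with $\{|y|>1\}$. The point $y$ represents the unit normal of the hyperbolic plane $\{x\cdot y=1\}$.

For a $\Gamma$-body $C$, let $\bar C$ be its closure in $\mathbb R^3$ and put $\Lambda=\bar C\cap S^2$. Thus $\partial\bar C=\partial C\cup\Lambda$. We use two standard facts [EM, Ka].

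**(F1)** The nearest-point retraction onto $C$ extends continuously to the closed ball. It fixes $\Lambda$ and sends all other points into $C$. It shortens curves at distance at least $t$ from $C$ by a factor of at least $\cosh t$.

**(F2)** An equivariant homeomorphism $f:C_1\to C_2$ is a quasi-isometry. It extends to a homeomorphism $\bar C_1\to\bar C_2$, and maps each ray $[p,\xi)$ to within a uniform distance of $[f(p),f(\xi))$.

An admissible metric develops $\tilde M$, preserving orientation, onto a $\Gamma$-body $C$ with $\Gamma=\pi_1M$ [CEG]. Put $\tilde S=\partial\tilde M$. Let $X:\tilde S\to\mathbb H^3$ be the position vector and $N:\tilde S\to dS$ the outer unit normal. We treat the two cases of Theorem 1 together by setting
$$(Y,\nu,\varepsilon)=(X,N,1)\ \text{ in case (I)},\qquad (Y,\nu,\varepsilon)=(N,X,-1)\ \text{ in case (III)}.$$
Then $h=\langle dY,dY\rangle$. Put $b=\mathrm{II}=\langle dX,dN\rangle=h(B\cdot,\cdot)$. With $\nabla$ the connection of $h$, the tensor $\nabla b$ is totally symmetric, and
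$$d\nu=dY\circ B,\qquad \nabla^2Y=\varepsilon(hY-b\nu),\qquad \det B=\kappa:=1+\varepsilon K.\tag{1}$$

For a fixed vector $p$, the functions $y=-\langle Y,p\rangle$ and $z=-\langle\nu,p\rangle$ therefore satisfy
$$\nabla^2y=\varepsilon(yh-zb),\qquad z^2=y^2+\varepsilon\big(\langle p,p\rangle-|\nabla y|^2\big).\tag{2}$$
This gives the Darboux equation, which is elliptic where $z\neq0$:
$$\det{}_h(\nabla^2y-\varepsilon yh)=\kappa\,\big(y^2+\varepsilon\langle p,p\rangle-\varepsilon|\nabla y|^2\big).\tag{3}$$

For $p\in C$ we write $\varphi=-\langle X,p\rangle=\cosh d(p,X)$ and $\sigma=-\langle N,p\rangle\ge0$. Thus $\sigma$ is the hyperbolic sine of the distance from $p$ to the tangent plane. By (2), along a unit speed geodesic of $\mathrm{III}$,
$$\sigma''+\sigma>0.\tag{4}$$

**Lemma 2.1.** *The conditions in Theorem 1 are necessary.*

*Proof.* The curvature conditions say that $\kappa>0$. Consider a closed unit speed geodesic of $\mathrm{III}$ in $\tilde S$, of length $\ell$. Along it $N''+N=\beta X$ with $\beta>0$. So $\int N=\int\beta X$ is a positive multiple of a point $p\in C$.

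Take $p$ as origin and write $N=(\sigma,n)$. Then $\int n=0$ and $\int\sigma>0$. Also $|n|^2=1+\sigma^2$ and $|n'|^2=1+\sigma'^2$. By (4),
$$\int\big(|n'|^2-|n|^2\big)=-\int\sigma(\sigma''+\sigma)<0.$$
Wirtinger's inequality gives $\ell>2\pi$. ∎

**Lemma 2.2.** *For an admissible metric, every support plane of $\bar C$ touches it at exactly one point. The only support plane at $\xi\in\Lambda$ is the tangent plane of $S^2$.*

*Proof.* Since $\mathrm{II}>0$, no open geodesic segment in $C$ meets $\partial C$. This gives the first claim. If a support plane at $\xi$ met $\mathbb H^3$, a ray in $C$ ending at $\xi$ would be asymptotic to that plane, and hence to $\partial C$. A limit of $\Gamma$-translates of the ray would then be a complete geodesic in $C$ meeting $\partial C$. ∎

## 3. The count

The index of a map $F$ on a bounded open subset of $\mathbb R^3$ is the Brouwer degree of $\mathrm{id}-F$ over $0$. An isolated fixed point of nonzero index *persists*: every map uniformly close to $F$ near that point has a fixed point nearby.

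Let $Q_1,Q_2\subset\mathbb R^3$ be compact convex bodies, with continuous retractions $\pi_j:\mathbb R^3\to Q_j$. Let $f:Q_1\to Q_2$ be an orientation-preserving homeomorphism. An *exterior fixed point* is either

- a fixed point of $f\pi_1$ outside $Q_1$ (first kind), or
- a fixed point of $f^{-1}\pi_2$ outside $Q_2$ (second kind).

**Lemma 3.1.** *Suppose that $f$ has no fixed point on $\partial Q_1$, and that every exterior fixed point is isolated and has index $1$. Then there are exactly two exterior fixed points.*

*Proof.* By compactness the numbers $n_1,n_2$ of points of each kind are finite. A map $\mathbb R^3\to\mathbb R^3$ with bounded image has total index $1$. Hence
$$1=\deg(\mathrm{id}-f,\operatorname{int}Q_1)+n_1,\qquad 1=\deg(\mathrm{id}-f^{-1},\operatorname{int}Q_2)+n_2.$$
Now $(\mathrm{id}-f^{-1})\circ f=-(\mathrm{id}-f)$. Since $f$ preserves orientation and the dimension is odd, the two degrees are opposite. Add the equations. ∎

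The first hypothesis can be arranged by a small motion. We use Haar measure on $G$.

**Lemma 3.2.** *(a) Let $Y_1,Y_2$ be locally Lipschitz maps from a surface to $\mathbb H^3$, or to $dS$. For almost every $A\in G$ we have $AY_2(u)\ne Y_1(u)$ for all $u$.*

*(b) Let $f$ be as in (F2). For almost every $A\in G$, the map $Af$ has no fixed point in $\Lambda_1$. Moreover, $\Lambda_1$ has zero area.*

*Proof.* It suffices to consider $A$ in a compact subset of $G$.

(a) Cover a compact part of the surface by $O(r^{-2})$ disks of radius $r$. The set of $A$ that give a coincidence in one disk has measure $O(r^3)$. Let $r\to0$.

(b) We may assume that $o\in C_1$ and $f(o)=o$. Let $\rho_1,\rho_2$ be the two actions, and put $r_j(\gamma)=e^{-d(o,\rho_j(\gamma)o)}$. The points of $S^2$ that retract into a small open subset of $\partial C_j$ form a nonempty open set with disjoint translates. The conformal factor of $\rho_j(\gamma)$ on $S^2$ is everywhere at least $r_j(\gamma)$. Comparing areas gives
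$$\sum_\gamma r_j(\gamma)^2<\infty\qquad(j=1,2).$$

Let $\xi\in\Lambda_1$. By cocompactness, $[o,\xi)$ passes within a fixed distance of $\rho_1(\gamma)o$ for infinitely many $\gamma$. By (F2), $[o,f(\xi))$ passes within a fixed distance of $\rho_2(\gamma)o$ for the same $\gamma$. So for infinitely many $\gamma$ we have $\xi\in D_1(\gamma)$ and $f(\xi)\in D_2(\gamma)$. Here $D_j(\gamma)$ is the shadow of a ball of fixed radius about $\rho_j(\gamma)o$, a spherical disk of radius $O(r_j(\gamma))$.

The set of $A$ for which $AD_2(\gamma)$ meets $D_1(\gamma)$ has measure $O(r_1(\gamma)^2+r_2(\gamma)^2)$. The Borel–Cantelli lemma now gives both claims. ∎

## 4. Uniqueness for the induced metric

We prove Theorem 2. For $A\in G$, consider the map $Af$ from $Q_1=\bar C_1$ to $Q_2=A\bar C_2$. Use the nearest-point retractions, preceded by the radial retraction of $\mathbb R^3$ onto the closed ball.

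**Step 1. For every $A$ there are at most two exterior fixed points.**

Let $y=Af(\pi_1y)$ lie outside $\bar C_1$. If $\pi_1y$ were in $\Lambda_1$, then $y$ would be in $S^2$, and (F1) would give $y=\pi_1y\in\bar C_1$. So $\pi_1y\in\partial C_1$ and $y\in\mathbb H^3\setminus C_1$.

Near $y$, the retraction $\pi_1$ shortens curves by a definite factor, and $Af$ preserves the lengths of their images. Thus $Af\pi_1$ is a strict contraction of a small hyperbolic ball about $y$. So $y$ is isolated and has index $1$. The second kind is symmetric.

By Lemmas 3.1 and 3.2, almost every $A$ has exactly two exterior fixed points. Since they persist, no $A$ has three.

**Step 2. The map $f$ preserves hyperbolic distances between boundary points.**

Take distinct points $x_1,x_2,x_3\in\partial C_1$. Choose an outer normal ray to $C_1$ at each $x_i$, and one to $C_2$ at each $f(x_i)$. For $s\in\mathbb R$, let

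- $p_i(s)$ be the point at distance $\max(s,0)$ along the ray from $x_i$;
- $q_i(s)$ be the point at distance $\max(-s,0)$ along the ray from $f(x_i)$.

If $Aq_i(s)=p_i(s)$ and $s\neq0$, this point is an exterior fixed point. It is of the first kind if $s>0$, and of the second kind if $s<0$.

By (F1), normal rays at distinct points have distinct ideal endpoints. Two such rays satisfy $d(\alpha(s),\alpha'(t))=s+t+O(1)$ for $s,t\ge0$. Hence, uniformly on $\mathbb R^2$,
$$D_{ij}(s_i,s_j):=d\big(p_i(s_i),p_j(s_j)\big)-d\big(q_i(s_i),q_j(s_j)\big)=s_i+s_j+O(1).$$
So $(D_{12},D_{23},D_{31}):\mathbb R^3\to\mathbb R^3$ is a bounded continuous perturbation of an invertible linear map. By Brouwer's theorem it has a zero $(s_1,s_2,s_3)$. The triples $(p_i(s_i))$ and $(q_i(s_i))$ are then congruent. Since three points lie in a plane, the congruence can be chosen to preserve orientation. Thus some $A\in G$ satisfies $Aq_i(s_i)=p_i(s_i)$ for all $i$.

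We claim that all the $s_i$ vanish.

- If none vanishes, $A$ has three exterior fixed points.
- Suppose only $s_3$ vanishes. Move $A$ slightly so that $Aq_3(\delta)=p_3(\delta)$ for a small $\delta>0$. The other two fixed points persist, so there are three.
- Suppose $s_2=s_3=0\ne s_1$. Moving out along a normal ray strictly increases the distance to every point of the body. So $D_{23}(\delta,0)>0>D_{23}(0,-\delta)$. Hence $D_{23}$ vanishes at an interior point $(s_2',s_3')$ of the segment from $(\delta,0)$ to $(0,-\delta)$, where both coordinates are nonzero. For small $\delta$, a slight change of $A$ gives $Aq_i(s_i')=p_i(s_i')$ for $i=2,3$. The first fixed point persists, so again there are three.

Each case contradicts Step 1. Therefore $D_{12}(0,0)=0$, that is, $d(x_1,x_2)=d(f(x_1),f(x_2))$.

**Step 3. Conclusion.** A distance-preserving map between subsets of $\mathbb H^3$ extends to an isometry of $\mathbb H^3$. By cocompactness $\Lambda_j$ lies in the closure of $\partial C_j$, so $C_j$ is the closed convex hull of $\partial C_j$. Hence the extension of $f|_{\partial C_1}$ maps $C_1$ onto $C_2$. It is also unique, and therefore equivariant. This proves Theorem 2. ∎

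Given two admissible metrics with the same induced metric, apply Theorem 2 to the lift $f$ of $\mathrm{id}_M$. The geodesic homotopy from $f$ to the resulting isometry is equivariant and is constant on the boundary. This proves uniqueness in (I).

## 5. Uniqueness for the third fundamental form

We apply the same count to polar bodies.

### The retraction

Let $C$ come from an admissible metric, with $o\in\operatorname{int}C$. Put
$$\lambda(y)=\max_{x\in\bar C}x\cdot y,\qquad C^*=\{\lambda\le1\}.$$
By Lemma 2.2, for $y\ne0$ the maximum is attained at a single point $x(y)=\nabla\lambda(y)$. This point depends continuously on $y$, and smoothly off the cone $\mathbb R_+\Lambda$. The body $C^*$ contains the closed unit ball, and $\partial C^*=N(\tilde S)\cup\Lambda$. The map $x:\partial C^*\to\partial\bar C$ is a homeomorphism. It preserves orientation because $x(y)\cdot y>0$.

On $\{|y|\ge1\}$ consider the equation
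$$\dot y=\frac{x(y)}{\lambda(y)}-y.\tag{5}$$
Put $\omega=y/|y|$. For every $\xi\in\Lambda$, the component $x^\perp$ of $x(y)$ orthogonal to $\omega$ satisfies
$$|x^\perp|^2\le1-\lambda(\omega)^2\le2(1-\xi\cdot\omega)=|\omega-\xi|^2.$$
So $|\dot\omega|=O(\operatorname{dist}(\omega,\Lambda))$. By Gronwall's inequality, no trajectory enters or leaves the cone $\mathbb R_+\Lambda$. On the cone the motion is radial, with $|y|^{\displaystyle\cdot}=|y|^{-1}-|y|$. Solutions are therefore unique, and (5) defines a continuous flow.

On $\{\lambda\ge1\}\setminus\Lambda$ we have
$$\dot\lambda=\frac{|x|^2}{\lambda}-\lambda<0,\qquad \frac d{dt}\big(|y|^2-1\big)=-2\big(|y|^2-1\big),\qquad |\dot y|^2\le|y|^2-1.$$
Stop each trajectory when it reaches $C^*$. The stopped flow is continuous, because $\partial C^*\setminus\Lambda$ is crossed transversally, $\Lambda$ is not reached in finite time, and points near $\Lambda$ move little. The speed decays exponentially. So, as $t\to\infty$, the stopped flow converges locally uniformly to a continuous retraction $\pi:\mathbb R^3\to C^*$. If $y\notin C^*$ and $\pi(y)\notin\Lambda$, the trajectory avoids the cone and stops in finite time, so $\pi$ is smooth near $y$.

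Off the cone, the level set $\{\lambda=a\}$ with $a\ge1$ is the surface of unit normals $N$ of the strictly convex surface $a^{-1}\partial C$. The corresponding point $X$ of that surface is $x(y)/\lambda(y)$. So (5) says that $\dot N$ is a positive multiple of $X$. In the de Sitter metric, the trajectories are therefore timelike and orthogonal to the level sets. Parametrize them by $-\lambda$, so that $\dot N=\psi X$ with $\psi>0$. Then
$$\langle dN,dN\rangle^{\displaystyle\cdot}=2\psi\,\langle dX,dN\rangle>0.$$
Thus *$\pi$ maps each level set $\{\lambda=a\}$, $a>1$, to $\partial C^*$ by a map that is strictly expanding wherever its value is not in $\Lambda$.*

### At most two exterior fixed points

Take two admissible metrics with the same third fundamental form $h$, placed so that $o\in\operatorname{int}C_1\cap\operatorname{int}C_2$. The lift $f$ of $\mathrm{id}_M$ induces an orientation-preserving homeomorphism $f^*:\partial C_1^*\to\partial C_2^*$. It satisfies $f^*\circ N_1=N_2$ and equals $f$ on $\Lambda_1$. Extend it radially to $C_1^*\to C_2^*$.

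Let $y$ be a fixed point of $F=f^*\pi_1$ outside $C_1^*$. Then $\pi_1y\notin\Lambda_1$, since otherwise $y\in S^2\subset C_1^*$. So $F$ is smooth near $y$, with values in the spacelike surface $N_2(\tilde S)$. Let $m$ be the restriction of $dF_y$ to the tangent plane of this surface. Then $\det(1-dF_y)=\det(1-m)$. The map $m$ is the composition of three maps:

1. orthogonal projection, along a timelike line, onto the tangent plane of the level set of $\lambda_1$, which does not decrease lengths;
2. the derivative of $\pi_1$ on that level set, which strictly increases lengths;
3. the isometry $df^*$.

All three preserve orientation when spacelike planes are co-oriented by time. So $\det m>0$, and both eigenvalues of $m$ have modulus greater than $1$. They are complex conjugates, or both greater than $1$, or both less than $-1$. In each case $\det(1-m)>0$. Thus $y$ is isolated and has index $1$. The second kind is symmetric.

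Now replace $C_2$ by $AC_2$, with $A$ generic and close to the identity. Near any given exterior fixed point the maps depend continuously on $A$, so that point persists. Lemmas 3.1 and 3.2 show that *there are at most two exterior fixed points in every such position.*

### Three exterior fixed points

Suppose that $B_1\neq B_2$ at some point $u_0\in\tilde S$. Both are positive, and by (1) they have the same determinant. So $B_1^{-1}B_2$ has eigenvalues $\mu$ and $\mu^{-1}$, with $0<\mu<1$.

Move $C_2$ by an element of $G$ so that $X$, $N$ and $dN$ agree at $u_0$ for the two bodies. Call the common values $X_0,N_0$. Use $dN$ to identify $T=T_{u_0}\tilde S$ with $\{X_0,N_0\}^\perp$. Choose the origin on the common normal line, slightly inside both bodies. Let $A_\tau$ be the outward translation along this line by a small $\tau>0$, and consider the pair $C_1$, $A_\tau C_2$.

The point $N_0$ lies outside $(A_\tau C_2)^*$ and flows radially to $A_\tau N_0$. So it is an exterior fixed point of the second kind.

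We now find two of the first kind. The trajectory for $C_1$ that ends at $N_1(u)$ can be smoothly parametrized backwards as $N_1(u)-sX_1(u)+O(s^2)$, with $s\ge0$. We need two solutions, with $s>0$, of
$$A_\tau N_2(u)=N_1(u)-sX_1(u)+O(s^2).\tag{6}$$
The components along $T$ and $X_0$ are coordinates on $dS$ near $N_0$. Put $u=\exp_{u_0}v$ and $a_j=b_j(v,v)$. By (1), $X_1(u)=X_0+B_1v+O(|v|^2)$, and the coordinates of $N_j(u)$ are
$$v-\tfrac16|v|^2v+\tfrac16a_jB_jv+O(|v|^4),\qquad \tfrac12a_j+O(|v|^3).$$

Replace $(v,s,\tau)$ by $(\delta v,\delta^2s,\delta^2)$, and divide the two components of (6) by $\delta^3$ and $\delta^2$. As $\delta\to0$ the equations converge, locally uniformly, to
$$a_2B_2v=(a_1-6s)B_1v,\qquad a_1-a_2-2s=2.$$
In a $b_1$-orthonormal eigenbasis of $B_1^{-1}B_2$ we have $a_1=v_1^2+v_2^2$ and $a_2=\mu v_1^2+\mu^{-1}v_2^2$. The system becomes
$$(\mu a_2-a_1+6s)v_1=0,\qquad(\mu^{-1}a_2-a_1+6s)v_2=0,\qquad a_1-a_2-2s=2.$$
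It has the two solutions
$$v_2=0,\qquad v_1^2=\frac6{(1-\mu)(2-\mu)},\qquad s=\frac{1+\mu}{2-\mu}>0.$$
Both are nondegenerate. Indeed, the coefficient of $v_2$ in the second equation is $(\mu^{-1}-\mu)a_2\neq0$ there, and on $v_2=0$ the other two equations reduce to a nonsingular linear system in $(v_1^2,s)$. So both solutions persist for small $\delta$.

This gives three exterior fixed points, a contradiction. Hence $B_1=B_2$ everywhere. The induced metrics $h(B_j\cdot,B_j\cdot)$ then agree, and §4 gives uniqueness in (III). ∎

## 6. Openness

Say that $h$ is *realized* if it is the form $\mathrm I$, respectively $\mathrm{III}$, of an admissible metric.

**Proposition 6.1.** *If $h_0$ is realized, then so is every smooth metric close to $h_0$.*

*Proof.* Let $D_0$ and $\rho_0$ be the developing map and holonomy of a metric realizing $h_0$. Let $X_0,Y_0,\nu_0,b_0$ be its boundary data.

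**Nearby surfaces.** Fix $u_0\in\tilde S$. Choose $\theta\in C_c^\infty(\tilde M)$ with $\theta\ge0$, $\sum_\gamma\theta\circ\gamma^{-1}=1$, and $\theta=1$ near $u_0$. For $\rho\in\operatorname{Hom}(\Gamma,G)$ near $\rho_0$, define the $4\times4$ matrix
$$T_\rho(u)=\sum_\gamma\theta(\gamma^{-1}u)\,\rho(\gamma)\rho_0(\gamma)^{-1}.$$
It satisfies $T_\rho(\gamma u)=\rho(\gamma)T_\rho(u)\rho_0(\gamma)^{-1}$.

Let $w=dY_0(v)+\psi\nu_0$, where $v$ is a vector field and $\psi$ a function on $S$, both small in $C^{3,\alpha}$. Rescale $T_\rho(Y_0+w)$ to lie on the quadric containing $Y_0$. This gives a $\rho$-equivariant surface $Y_{\rho,w}$. Let $\Phi(\rho,w)$ be its induced metric on $S$.

If $\Phi(\rho,w)$ is smooth, then it is realized. Indeed, $Y=Y_{\rho,w}$ is then smooth, by elliptic regularity for (3) applied locally to four independent vectors $p$ with $z\ne0$. Let $X$ be $Y$ in case (I), and the future unit normal of $Y$ in case (III). It is $C^2$-close to $X_0$, hence strictly convex. Extend $T_\rho^{-1}X-X_0$ to a $C^1$-small, smooth, $\rho_0$-equivariant map $\zeta$ on $\tilde M$. After rescaling, $T_\rho(D_0+\zeta)$ is an equivariant immersion $\tilde M\to\mathbb H^3$ extending $X$. It pulls back the required admissible metric.

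To remove the action of $G$, fix $0\ne e\in T_{u_0}\tilde S$. Let $\mathcal W$ be the space of those $w\in C^{3,\alpha}$ that satisfy, at $u_0$, the six linear conditions
$$w=0,\qquad d\psi=0,\qquad \nabla_ev\in\mathbb Re.$$
For small $w\in\mathcal W$, all the surfaces $Y_{\rho,w}$ have the same point, the same oriented tangent plane and the same direction $dY(e)$ at $u_0$. Only the identity of $G$ preserves these data. Also, $Y_{\rho,w}$ determines $\rho$ and $w$. So the uniqueness already proved gives:

$(*)$ *Near $(\rho_0,0)$, with $w\in\mathcal W$, the map $\Phi$ takes each smooth value at most once.*

**A target space with no loss of derivatives.** For a symmetric 2-tensor $k$, put $Pk=\operatorname{div}\operatorname{div}k-\Delta\operatorname{tr}k$, computed with $h_0$. Let
$$\mathcal T=\{k\in C^{2,\alpha}:Pk\in C^{1,\alpha}\},$$
a Banach space under the graph norm. In coordinates, the principal part of $Pk$ is $(2k_{12,12}-k_{11,22}-k_{22,11})/\det h_0$. For $k_{ij}=\langle Y_i,Y_j\rangle$ the third derivatives of $Y$ cancel:
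$$2k_{12,12}-k_{11,22}-k_{22,11}=2\langle Y_{11},Y_{22}\rangle-2\langle Y_{12},Y_{12}\rangle.$$
So $\Phi$ maps into $\mathcal T$ and is differentiable in $w$, with $\Phi$ and $\partial_w\Phi$ jointly continuous. At $(\rho_0,0)$ the derivative is
$$\mathcal Dw=\mathcal L_vh_0+2\psi b_0.$$

Consider the operator $v\mapsto\mathcal L_vh_0 \bmod b_0$, between bundles of rank two. It is elliptic, because the symmetric product of two covectors is never definite. Deforming $b_0$ linearly to $h_0$ turns it into the operator $\bar\partial$ on vector fields. By Riemann–Roch, its real index is $3\chi(S)=6\chi(M)$.

Suppose $k\in\mathcal T$ equals $\mathcal L_vh_0+2\psi b_0$ with $v\in C^{3,\alpha}$ and $\psi\in C^{2,\alpha}$. Since $\mathcal L_vh_0\in\mathcal T$, we get $P(\psi b_0)\in C^{1,\alpha}$. The operator $\psi\mapsto P(\psi b_0)$ is elliptic because $b_0>0$, so $\psi\in C^{3,\alpha}$.

Thus $\mathcal D:C^{3,\alpha}\to\mathcal T$ has the same kernel and cokernel as the first-order operator above. Its restriction to $\mathcal W$ has index $-d$, where $d=6-6\chi(M)$. Write $\mathcal W=\mathcal W_0\oplus\mathcal W_1$, with $\mathcal W_0$ the kernel. Choose a complement $Z$ of $\mathcal D(\mathcal W)$ consisting of smooth tensors. Then
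$$\dim Z=d+\dim\mathcal W_0.$$

For $(\rho,w_0,h)$ near $(\rho_0,0,h_0)$, the Banach space implicit function theorem with parameters solves
$$\Phi(\rho,w_0+w_1)=h+k,\qquad w_1\in\mathcal W_1,\quad k\in Z.$$
The solution $k=k_h(\rho,w_0)$ is continuous in all variables. By $(*)$, the map $k_{h_0}$ is injective. It remains to show that $k_h$ has a zero for $h$ near $h_0$.

**Invariance of domain.** The manifold $M$ is homotopy equivalent to a 2-complex with one vertex, $n_1$ edges and $n_2$ faces. So $\operatorname{Hom}(\Gamma,G)$ is a fibre of a morphism $G^{n_1}\to G^{n_2}$ of smooth complex varieties. An irreducible component $V$ through $\rho_0$ therefore has real dimension at least $6(n_1-n_2)=d$. Since $k_{h_0}$ is injective, $V\times\mathcal W_0$ has exactly the dimension of $Z$.

A complex variety can be triangulated, and its singular set has real codimension at least two. So a small closed star of $(\rho_0,0)$ in $V\times\mathcal W_0$ is a mod 2 cycle relative to its link. By injectivity, $k_{h_0}$ does not vanish on the link. Its mod 2 degree is therefore defined and constant over points near $0$. Over the image of an interior point of a top-dimensional simplex this degree is $1$, again by injectivity.

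For $h$ near $h_0$, the map $k_h$ also has degree $1$ over $0$. Hence it has a zero. ∎

## 7. Closedness

**Proposition 7.1.** *Let $h_n\to h_\infty$ smoothly, where each $h_n$ is realized and $h_\infty$ satisfies the conditions of Theorem 1. Then $h_\infty$ is realized.*

Let $g_n$ realize $h_n$, with body $C_n$. We pass to subsequences freely. The functions $\kappa_n$ lie between two positive constants. So does the product of the principal curvatures of $\partial C_n$, which is $\kappa_n^{\varepsilon}$.

### Step 1. The bodies do not collapse

Choose any points $u_n\in\tilde S$, and place $C_n$ so that $X_n(u_n)=o$. *We claim that every Hausdorff limit $Q$ of the $\bar C_n$ has nonempty interior.*

Suppose $\dim Q=2$. Take a small disk in its relative interior, with centre $x_0$. Over this disk, $\partial C_n$ contains the graph of a convex function $q_n$, and $q_n\to0$ uniformly. For $\delta>0$ and large $n$, the function $q_n-\delta|x-x_0|^2$ has an interior maximum, where $0\le D^2q_n\le2\delta$. The Euclidean principal curvatures are $O(\delta)$ there. So are the hyperbolic ones, since the two metrics have the same geodesics and are comparable near $x_0$. For small $\delta$ this contradicts the lower bound on their product.

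Suppose $\dim Q\le1$. Then the Euclidean area of $\partial\bar C_n$ tends to $0$. In case (I) this is impossible, because the intrinsic unit disk about $u_n$ has definite area and lies within distance $1$ of $o$. In case (III), $\partial C_n$ has hyperbolic area at least $\int_S\kappa_n\,dA_{h_n}$, so $Q$ is not a point.

There remains case (III) with $Q$ a segment. Here we use the length condition. After applying a convergent sequence of isometries, we may assume that $Q$ is vertical and that $o$ lies in its relative interior and in each $\operatorname{int}C_n$. Take $p=o$. At the point of $\partial C_n$ with Euclidean unit normal $\omega$,
$$N_n=\frac{(\lambda_n(\omega),\omega)}{\sqrt{1-\lambda_n(\omega)^2}},\qquad \sigma_n=\frac{\lambda_n(\omega)}{\sqrt{1-\lambda_n(\omega)^2}}.$$
On the circle of horizontal $\omega$, both $\lambda_n$ and its derivative $x_n(\omega)\cdot\omega'$ tend to $0$. By Lemma 2.2, this circle gives a loop in $\tilde S$. Its $h_n$-length tends to $2\pi$, and $\sigma_n\to0$ on it. On the other hand, $\omega$ is never vertical where $\sigma_n$ is below a fixed small constant.

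Call a sequence of loops $\eta_n$ in $\tilde S$, defined for infinitely many $n$, *thin* if $\max_{\eta_n}\sigma_n\to0$ and $\omega$ has nonzero winding number about the vertical axis along $\eta_n$. Let $\ell\le2\pi$ be the infimum of the limiting lengths of thin sequences. By a diagonal argument, some thin sequence attains it.

Fix $\delta\in(0,1)$ below the injectivity radii of all the $h_n$. By (4) and comparison with a cosine, on a geodesic of length at most $\delta$ the function $\sigma_n$ is at most twice its larger endpoint value. An arc of length at most $\delta$ can be deformed to its chord using such geodesics, with endpoints on the arc. So replacing one such arc of each $\eta_n$ by its chord preserves thinness.

It follows that $\ell\ge\delta$, since otherwise the loops could be replaced by constant loops. Parametrize the minimizing loops at constant speed on $\mathbb R/\ell\mathbb Z$. Their projections to $S$ subconverge to a 1-Lipschitz loop $\eta$ that is contractible in $M$. If $d_{h_\infty}(\eta(s),\eta(t))<|s-t|<\delta$, passing to chords would lower $\ell$. So $\eta$ is a closed geodesic of $h_\infty$ of length $\ell\le2\pi$. This contradicts the hypothesis and proves the claim.

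### Step 2. The curvature is bounded

Let $H_n=\operatorname{tr}B_n$, and apply Step 1 with $u_n$ a maximum point of $H_n$. Along a subsequence, all the $C_n$ contain a fixed ball, with centre $p$ and radius $r$. Thus $\sigma\ge\sinh r$. We drop the index $n$. The constants $c_1,c_2>0$ below do not depend on it.

Let $L=b^{ij}\nabla_i\nabla_j$, where $(b^{ij})$ is the inverse of $b$. Work in an orthonormal eigenframe of $B$, with eigenvalues $k_i$. The Codazzi equation gives Simons' identity $\Delta b=\nabla^2H+K(2b-Hh)$. Combining it with the Laplacian of $\log\det B=\log\kappa$ gives
$$LH=\Delta\log\kappa+\sum_{i,j,l}\frac{b_{ijl}^2}{k_ik_j}+K\Big(\frac{H^2}{\kappa}-4\Big).$$
By Cauchy–Schwarz, $H_i^2=(\sum_jb_{ijj})^2\le H\sum_jb_{ijj}^2/k_j$. So the sum in the display is at least $b^{ij}H_iH_j/H$. Since $H\ge2\sqrt\kappa$, we obtain
$$L\log H\ge-c_1H.$$

From (2) and $dz=dy\circ B$,
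$$Ly=\varepsilon(yH/\kappa-2z),\qquad Lz=\langle\nabla\log\kappa,\nabla y\rangle+\varepsilon(2y-zH).$$
Here $(y,z)=(\varphi,\sigma)$ in case (I) and $(y,z)=(\sigma,\varphi)$ in case (III). In both cases $|\nabla y|^2=\varphi^2-\sigma^2-1$, and so
$$L\varphi\le c_1H\varphi,\qquad L\sigma\le c_1\varphi-c_2H\sigma.$$

Put $m=(2c_1+1)/c_2$ and $W=H/(\varphi\sigma^m)$. Since $H$ is $\Gamma$-invariant and $\varphi$ is proper, $W$ attains a maximum on $\tilde S$. At that point
$$0\ge L\log W\ge L\log H-\frac{L\varphi}{\varphi}-m\frac{L\sigma}{\sigma}\ge H-mc_1\frac\varphi\sigma.$$
Hence $W\le mc_1(\sinh r)^{-m-1}$ everywhere. At $u_n$ we have $\sigma\le\varphi=\cosh d(o,p)$. So $\max H_n$ is bounded.

The forms $b_n$ are therefore bounded above and below. At any point $u$, take $p=\nu(u)$ in (3). On a disk of fixed radius about $u$, the function $y$ is bounded in $C^2$ and $|z|\ge1/2$. Differentiating (3) shows that each first derivative $y'$ of $y$ solves a uniformly elliptic equation $a^{ij}y'_{ij}=O(1)$. In two dimensions, such an equation gives an interior $C^{1,\alpha}$ bound for some $\alpha>0$, with no continuity assumption on the coefficients [GT, Theorem 12.4]. Schauder estimates then bound all derivatives of $y$, and by (2) all derivatives of $b_n$.

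Thus $\mathrm I_n$, $\mathrm{II}_n$ and $\mathrm{III}_n$ subconverge smoothly to positive definite forms.

### Step 3. The diameter is bounded

Let $\rho_n$ be the holonomy of $g_n$. Normal coordinates identify $E_n=\mathbb H^3/\rho_n(\Gamma)$ with $M\cup(S\times[0,\infty))$. The metric on the second piece is
$$dt^2+\cosh^2t\;\mathrm I_n+2\cosh t\sinh t\;\mathrm{II}_n+\sinh^2t\;\mathrm{III}_n.\tag{7}$$
Let $\xi_n:\tilde S\to S^2\setminus\Lambda_n$ send a point to the end of its normal ray. This diffeomorphism pulls back the visual metric from $p\in\mathbb H^3$ to
$$(\mathrm I_n+2\,\mathrm{II}_n+\mathrm{III}_n)/\langle X_n+N_n,p\rangle^2.\tag{8}$$

We use two classical facts [Ah, Ka]. A bi-Lipschitz homeomorphism of $\mathbb H^3$ extends to a quasiconformal homeomorphism of $S^2$. Quasiconformal homeomorphisms that fix three given points, and whose dilatations have a common bound almost everywhere, are equicontinuous.

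By (7), the identity $E_1\to E_n$ is bi-Lipschitz. So $\xi_n\xi_1^{-1}$ extends to a quasiconformal homeomorphism $F_n$ of $S^2$. By (8), its dilatation off $\Lambda_1$ is bounded independently of $n$. By Lemma 3.2(b), $\Lambda_1$ has zero area. So the $F_n$ are uniformly quasiconformal.

Suppose there are points $p_n\in C_n$ with $d(p_n,\partial C_n)\to\infty$. Place $p_n$ at $o$. The denominator in (8) is then $(\varphi+\sigma)^2$, which tends uniformly to infinity. So the images under $\xi_n$ of the unit disks of $(\tilde S,h_\infty)$ become uniformly small. Choose $A_n\in G$ so that $A_nF_n^{-1}$ fixes three given points. By equicontinuity, the images of these disks under $A_n\xi_1=A_nF_n^{-1}\xi_n$ also become uniformly small.

This is impossible, because from every viewpoint $q\in\mathbb H^3$ the $\xi_1$-image of some unit disk has definite visual size. For $q\in C_1$ this follows from cocompactness. Otherwise $q$ lies on the normal ray at some $u$. Seen from $X_1(u)$, the image of the unit disk about $u$ contains a cap of definite radius centred at $\xi_1(u)$, and this cap looks larger from $q$.

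So every point of $(M,g_n)$ is within bounded distance of $S$. The components of $S$ have bounded diameter and $M$ is connected. Hence $(M,g_n)$ has bounded diameter.

### Step 4. Passing to the limit

Take a base point in $S\times\{1\}$. By (7), the injectivity radius of $E_n$ there is bounded below. Such pointed complete hyperbolic manifolds subconverge geometrically to a complete hyperbolic manifold $(E,g_E)$ [CEG, Chapter 3]. This means that balls of any fixed radius about the base points embed in $E$, preserving base points, by maps that become isometric in the $C^\infty$ sense.

By Step 3, we get such embeddings $j_n$ of $M\cup(S\times[0,1])$. On $S\times[0,1]$ they subconverge smoothly to a map $j$, which is a local isometry for the limit of (7).

The map $j|_S$ is injective. To see this, place any boundary point of $C_n$ at $o$. By Step 2, the surface near that point is a uniformly convex graph over a disk of fixed radius. In a fixed neighbourhood of $o$, the points above the graph are interior to its convex hull, and the points below it lie outside $C_n$. So no other part of $\partial C_n$ comes near $o$. Distinct points of $S$ therefore stay a definite distance apart in $E_n$.

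Thus the embeddings $j_n|_S$ converge smoothly to the embedding $j|_S$. For one large $n$, choose a diffeomorphism $\Theta$ of $E$, $C^1$-close to the identity, with $\Theta j_n=j$ on $S$. Then $(\Theta j_n)^*g_E$ is a hyperbolic metric on $M$ whose boundary forms are the limits found in Step 2. It is admissible and realizes $h_\infty$. ∎

## 8. End of the proof of Theorem 1

Necessity is Lemma 2.1, and uniqueness was proved in §§4–5.

For existence, let $h$ satisfy the stated conditions, and let $h_0$ be any realized metric. Join $h_0$ to $h$ by scaling $h_0$ up to $Rh_0$, moving linearly to $Rh$, and scaling down to $h$. Scaling by a factor at least $1$ preserves the conditions. For large $R$, the metrics on the middle segment have $|K|<1$ and injectivity radius greater than $\pi$, so they satisfy the conditions too.

The set of realized parameters on this path is nonempty. It is open by Proposition 6.1 and closed by Proposition 7.1. Hence $h$ is realized. ∎

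**Remark.** Orientability of $M$, as opposed to $\tilde M$, was used only in §6. If $M$ is not orientable, apply §6 to its orientation cover and the lift of $h$. By uniqueness on that cover, the resulting surface satisfies $Y\circ\gamma=\rho(\gamma)Y$ for every $\gamma\in\Gamma$, where $\rho:\Gamma\to\operatorname{Isom}(\mathbb H^3)$ is close to $\rho_0$. The extension argument at the start of §6 then gives an admissible metric on $M$. So Theorem 1 also holds in this case.
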